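# Integrated volatility functionals under rough volatility: sharp rates and efficient estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate for estimating $\int_0^1 g(c_t)\,dt$ from $n$ equally spaced observations of an Itô process whose spot covariance $c$ is rough, for every smooth non-affine $g$. The rate depends on the roughness $H$ and on an exponent $\kappa\in[H,2H]$ that measures nonlinear feedback from the driving noise to the volatility. It is $n^{-1/2}\vee n^{-2H/(1+4H-2\kappa)}$. For $\kappa>1/2$ we give an efficient estimator. This covers stochastic Volterra models with leverage for all $H>1/4$. If the feedback is unrestricted, root-$n$ estimation is impossible for every $H<1/2$. The lower bound uses a martingale with non-constant volatility whose values on the sampling grid have exactly the law of Brownian motion.

## 1. Introduction

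Let $X$ be a $d$-dimensional Itô process with spot covariance $c_t$, observed at the times $i/n$, $0\le i\le n$. Quarticity, integrated betas, correlations and idiosyncratic variances all have the form
$$V=\int_0^1 g(c_t)\,dt .$$

**Previous results.** Building on the block method of Mykland and Zhang [17], Jacod and Rosenbaum [13] obtained an efficient root-$n$ central limit theorem for smooth $g$ when $c$ is an Itô semimartingale. Li, Liu and Xiu [15] obtained efficiency by a jackknife. Li and Liu [14] allowed long-memory volatility, and Chen [5] treated Hölder volatility of order greater than $1/2$. Efficiency bounds are proved in [9, 18].

These results do not cover rough volatility, whose regularity is $H<1/2$ [10]. As Chong and Todorov [8] note, many high-frequency tools depend critically on the volatility being a semimartingale. Recent work in the rough setting treats other targets, such as $H$ itself [7] and the leverage effect [6]. For general $g$ and $H<1/2$, a routine extension of the classical arguments gives the rate $n^{-2H/(1+2H)}$ (Remark 5). To my knowledge, neither the optimal rate nor the possibility of efficient estimation was known. This paper answers both questions.

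**The idea.** In their ANOVA for Itô processes, Mykland and Zhang [16] estimate a regression coefficient from a window in the past and use it to form the next residual. The residual sum of squares then behaves as if the true residuals were observed, apart from a bias that is quadratic in the error of the local estimate.

We use this decomposition for general $g$ and estimate the quadratic bias from products of distinct increments. One important term survives: the covariance between past squared returns and later volatility. We then prove that no estimator can remove it. In ANOVA terms, the data determine the total variance of squared returns, but they do not determine exactly how much of it the volatility explains.

Second-order corrections of plug-in estimators go back to [3, 4]. Our lower bound uses Bass's embedding [1]. It is related in spirit to fake Brownian motions [11, 2], which match one-dimensional marginals. Here the whole joint law on a grid is matched, with sharp control of the volatility.

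## 2. Setting and results

Write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|_p$ for the $L^p$ norm. Let $K$ be a compact convex set of positive semidefinite $d\times d$ matrices, with nonempty interior among the symmetric matrices. Let $g$ be $C^3$ on a neighbourhood of $K$. We identify $Dg(c)$ with a symmetric matrix. Fix
$$0<H\le \tfrac12,\qquad H\le\kappa\le 2H,\qquad L>0 .$$

The class $\mathcal P=\mathcal P(H,\kappa,L)$ consists of all processes
$$X_t=X_0+\int_0^t b_u\,du+\int_0^t\sigma_u\,dW_u,\qquad c_t=\sigma_t\sigma_t^\top\in K,\quad |b_t|\le L,$$
that satisfy the two conditions below for all $0\le s<t\le1$. Here $W$ is an $(\mathcal F_t)$-Brownian motion of any finite dimension, and $b,\sigma$ are progressively measurable.

**(R) Roughness.** $\|\sigma_t-\sigma_s\|_3\le L(t-s)^H$.

**(F) Feedback.** There is a decomposition
$$c_t=A_{s,t}+\int_s^t\Phi_{s,t}(u)\,dW_u+R_{s,t},\qquad \|R_{s,t}\|_{3/2}\le L(t-s)^\kappa,$$
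in which $A_{s,t}$ and the square-integrable function $\Phi_{s,t}(\cdot)$ are $\mathcal F_s$-measurable.

Condition (F) does not restrict ordinary leverage, which is the term linear in $dW$. The two extreme values of $\kappa$ have simple meanings.

- If $\kappa=H$, then (F) follows from (R) after a change of constant: take $R_{s,t}=c_t-c_s$. This is the class of all adapted volatilities of regularity $H$.
- The value $\kappa=2H$ covers exogenous volatility, whose path is $\mathcal F_0$-measurable. It also covers the usual stochastic Volterra models with leverage (Proposition 8).

Put
$$\rho=\min\Big\{\frac12,\ \frac{2H}{1+4H-2\kappa}\Big\},\qquad h_*=n^{-1/(1+4H-2\kappa)} .$$
Then $\rho=1/2$ if and only if $\kappa\ge1/2$. We will use
$$(nh_*)^{1/2}=h_*^{\kappa-2H},\qquad 1\le nh_*\le \sqrt n. \tag{1}$$

**The estimator.** Let $\Delta_iX=X_{i/n}-X_{(i-1)/n}$ and $Y_i=n\,\Delta_iX\,\Delta_iX^\top$. Choose integers $k\ge2$ and $\ell\ge1$ with $k+\ell\le n$, and put $h=k/n$. Blocks start at the times
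$$s\in\mathcal S=\{(\ell+jk)/n:\ 0\le j<\lfloor (n-\ell)/k\rfloor\},$$
and have index sets $I_s=\{ns+1,\dots,ns+k\}$. Let $\hat c_s$ be the projection onto $K$ of the past average $\ell^{-1}\sum_{i=ns-\ell+1}^{ns}Y_i$. Define
$$\hat g_s=g(\hat c_s)+\frac1k\sum_{i\in I_s}Dg(\hat c_s)[Y_i-\hat c_s]
+\frac1{k(k-1)}\sum_{\substack{i,j\in I_s\\ i<j}}D^2g(\hat c_s)[Y_i-\hat c_s,Y_j-\hat c_s], \tag{2}$$
and $\hat V_n=h\sum_{s\in\mathcal S}\hat g_s$.

For $g(c)=c_{22}-c_{12}^2/c_{11}$, the first two terms of (2) form the sum of squared estimated residuals used in [16]. The third term estimates and removes its quadratic bias.

**Theorem 1 (minimax rate).** If $g$ is not affine on $K$, then
$$\inf_{\tilde V_n}\ \sup_{\mathcal P}\ E|\tilde V_n-V|\ \asymp\ n^{-\rho},$$
where the infimum is over all estimators. The rate is attained by $\hat V_n$ with $\ell=\lceil n^{1/3}\rceil$ and $k=2\vee\lceil nh_*\rceil$.

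In particular, the rate for general adapted volatility is $n^{-2H/(1+2H)}$. For $\kappa=2H$ it is $n^{-\min(2H,1/2)}$, and the single choice $k=2$ is optimal for all $H$.

The obstruction is already present for one fixed process.

**Theorem 2.** Let $g$ be non-affine on $K$, let $\kappa<1/2$, and let $0<a_n=o(n^{-\rho})$. There is a martingale $X\in\mathcal P$, not depending on $n$, such that for every sequence of estimators and every $C>0$,
$$\limsup_{n\to\infty}P\big(|\tilde V_n-V|>Ca_n\big)\ge\tfrac12 .$$
This holds even if the estimators may depend on the law of $(X,c)$.

**Theorem 3 (efficiency).** Let $\kappa>1/2$, $k=\lceil\log n\rceil$ and $\ell=\lceil n^{1/3}\log n\rceil$. For every process in $\mathcal P$, stably in law,
$$\sqrt n\,(\hat V_n-V)\longrightarrow \Big(\int_0^1\upsilon(c_t)\,dt\Big)^{1/2}\mathcal N,\qquad \upsilon(c)=2\operatorname{tr}\big[(Dg(c)\,c)^2\big],$$
where $\mathcal N$ is an independent standard normal variable. The variance is consistently estimated by $h\sum_{s}\upsilon(\hat c_s)$.

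This is the efficient variance of the semimartingale theory [9, 13, 18]. The tuning does not depend on $H$ or $\kappa$. Section 7 extends the upper bounds to prices with jumps.

Below, constants implicit in $\lesssim$ depend only on $d,K,g,H,\kappa,L$ and the order of the moment considered. BDG denotes the Burkholder–Davis–Gundy inequality.

## 3. The upper bound

Let $\bar c_i=n\int_{(i-1)/n}^{i/n}c_t\,dt$. The analogue of the pure discretization error of [16] is
$$\mathcal O_n=\frac1n\sum_{s\in\mathcal S}\sum_{i\in I_s}Dg(c_s)[Y_i-\bar c_i].$$

**Proposition 4.** Put $\delta=\ell^{-1/2}+(\ell/n)^H$. Uniformly over $\mathcal P$, we have $\|\mathcal O_n\|_2\lesssim n^{-1/2}$ and
$$E|\hat V_n-V-\mathcal O_n|\lesssim h^{2H}+k^{-1/2}h^\kappa+\delta^3+\frac{\ell}{n}+n^{-1/2}\big(k^{-1/2}+h^H+\delta\big). \tag{3}$$

*Proof.* **Step 1: preliminaries.** Write $X=X_0+B+M$, where $B=\int b\,dt$ and $M=\int\sigma\,dW$. Then
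$$Y_i=\bar c_i+\xi_i+\alpha_i,\qquad \xi_i=n\,\Delta_iM\,\Delta_iM^\top-\bar c_i,$$
where $\alpha_i$ collects the terms containing $\Delta_iB$. The $\xi_i$ are martingale differences with bounded conditional moments of every order, and $\|\alpha_i\|_p\lesssim n^{-1/2}\le h^H$. This proves the bound on $\mathcal O_n$.

By (R), $\|c_t-c_s\|_3\lesssim(t-s)^H$. Projection onto $K$ is a contraction, so BDG gives $\|\hat c_s-c_s\|_3\lesssim\delta$.

We sum block errors $F_s$ in two ways. The bound $\|h\sum_sF_s\|_1\le\max_s\|F_s\|_1$ always holds. Call $F_s$ *centred* if it is $\mathcal F_{s+h}$-measurable and $E[F_s\mid\mathcal F_s]=0$. For centred errors, orthogonality gives
$$\Big\|h\sum_sF_s\Big\|_2\le n^{-1/2}k^{1/2}\max_s\|F_s\|_2. \tag{4}$$
The part of $[0,1]$ not covered by blocks contributes $O(\ell/n+h)$, and $h\le h^{2H}$.

**Step 2: the linear part.** Fix a block. Let $P$ be the second-order Taylor polynomial of $g$ at $\hat c_s$, and let $Q=D^2g(\hat c_s)$. The form $Q$ is bounded and $\mathcal F_s$-measurable. Denote the block averages of $Y_i,\bar c_i,\xi_i,\alpha_i$ by $\bar Y,\bar c,\bar\xi,\bar\alpha$. Expanding (2) around $c_s$ gives the exact identity
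$$\hat g_s=P(c_s)+DP(c_s)[\bar Y-c_s]+\mathcal U,\qquad \mathcal U=\frac1{k(k-1)}\sum_{i<j}Q[Y_i-c_s,Y_j-c_s].$$
Hence
$$\hat g_s-\frac1h\int_s^{s+h}g(c_t)\,dt=Dg(c_s)[\bar\xi+\bar\alpha]+E_1+E_2+E_3+\mathcal U,$$
where
$$\begin{aligned}
E_1&=(P-g)(c_s)+(DP-Dg)(c_s)[\bar c-c_s+\bar\alpha],\\
E_2&=\frac1h\int_s^{s+h}\big\{g(c_s)+Dg(c_s)[c_t-c_s]-g(c_t)\big\}\,dt,\\
E_3&=(DP-Dg)(c_s)[\bar\xi].
\end{aligned}$$
The terms $hDg(c_s)[\bar\xi+\bar\alpha]$ sum to $\mathcal O_n$.

Taylor's theorem gives $|(P-g)(c_s)|\lesssim|\hat c_s-c_s|^3$ and $|(DP-Dg)(c_s)|\lesssim|\hat c_s-c_s|^2$. By Hölder's inequality,
$$\|E_1\|_1\lesssim\delta^3+\delta^2h^H\lesssim\delta^3+h^{2H},\qquad \|E_2\|_1\lesssim h^{2H}.$$
The term $E_3$ is centred. Since $K$ is bounded and $E[|\bar\xi|^2\mid\mathcal F_s]\lesssim1/k$, we have $\|E_3\|_2\lesssim\delta k^{-1/2}$. Apply (4).

**Step 3: the quadratic part.** Write $Y_i-c_s=\eta_i+e_i$, where
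$$\eta_i=n\,\sigma_s\Delta_iW\,\Delta_iW^\top\sigma_s^\top-c_s .$$
Given $\mathcal F_s$, the $\eta_i$ are independent, with mean zero and bounded moments. By BDG and (R), $\sqrt n\,\|\Delta_iX-\sigma_s\Delta_iW\|_3\lesssim h^H$. Hölder's inequality then gives $\|e_i\|_{5/2}\lesssim h^H$.

Split $\mathcal U=\mathcal U_{ee}+\mathcal U_{\eta\eta}+\mathcal U_{e\eta}+\mathcal U_{\eta e}$, where the first letter refers to the earlier index. Clearly $\|\mathcal U_{ee}\|_1\lesssim h^{2H}$. The next two terms are sums of martingale differences in the later index. They are therefore centred, and
$$\|\mathcal U_{\eta\eta}\|_2\lesssim k^{-1},\qquad \|\mathcal U_{e\eta}\|_2\lesssim k^{-1/2}h^H .$$
By (4), their contributions are covered by (3).

The last term is
$$\mathcal U_{\eta e}=\frac1k\sum_{j\in I_s}Q[\Gamma_j,e_j],\qquad \Gamma_j=\frac1{k-1}\sum_{i\in I_s,\ i<j}\eta_i,\qquad \|\Gamma_j\|_{10}\lesssim k^{-1/2}.$$
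Thus $\|\mathcal U_{\eta e}\|_2\lesssim k^{-1/2}h^H$, and (4) handles $\mathcal U_{\eta e}-E[\mathcal U_{\eta e}\mid\mathcal F_s]$.

To bound the conditional mean, write
$$e_j=(\xi_j-\eta_j)+\alpha_j+(\bar c_j-c_s).$$
The first part is a martingale difference and contributes zero. The second contributes $O(k^{-1/2}n^{-1/2})$ in $L^1$.

For the third, take $t\in[(j-1)/n,j/n]$ and use (F). Given $\mathcal F_s$, the variable $\Gamma_j$ has mean zero, so it is orthogonal to $A_{s,t}-c_s$. It is also an even function of the Brownian increments after $s$, while $\int_s^t\Phi_{s,t}\,dW$ is odd. Therefore
$$\big\|E\big[Q[\Gamma_j,c_t-c_s]\,\big|\,\mathcal F_s\big]\big\|_1\lesssim\|\Gamma_j\|_3\,\|R_{s,t}\|_{3/2}\lesssim k^{-1/2}h^\kappa .$$
Averaging over $t$ and $j$ completes the proof. ∎

*Proof of the upper bound in Theorem 1.* With the stated tuning, $h\asymp h_*$. By (1),
$$h^{2H}\asymp k^{-1/2}h^\kappa\asymp n^{-2H/(1+4H-2\kappa)}.$$
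Also $\delta^3\lesssim n^{-1/2}+n^{-2H}$ and $\rho\le2H$. All other terms in Proposition 4 are $O(n^{-1/2})$. ∎

**Remark 5.** Suppose the third term of (2) is omitted. The block error is then $Dg(\hat c_s)[\bar\xi+\bar\alpha]+O_{L^1}(\delta^2+h^{2H})$. With $k=2$ and $\ell\asymp n^{2H/(1+2H)}$, the total error is $O(n^{-2H/(1+2H)})$. By Theorem 1, this uncorrected estimator is minimax when $\kappa=H$. The corrected estimator improves on this rate by a power of $n$ whenever $\kappa>H$ and $H<1/2$.

## 4. Proof of Theorem 3

Since $2H\ge\kappa>1/2$, the right side of (3) is $o(n^{-1/2})$. It remains to study $\sqrt n\,\mathcal O_n$. For $i\in I_s$ put $D_i=Dg(c_s)$.

The drift contributes
$$n^{-1/2}\sum_iD_i[\alpha_i]=2\sqrt n\sum_i\Delta_iB^\top D_i\,\Delta_iM+O(n^{-1/2}).$$
If $\Delta_iB$ is replaced by $\Delta_{i-1}B$, the first term on the right becomes a martingale sum with $L^2$ norm $O(n^{-1/2})$. By Cauchy–Schwarz, the $L^1$ cost of this replacement is
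$$\lesssim\Big(E\int_{1/n}^1|b_t-b_{t-1/n}|^2dt\Big)^{1/2}.$$
This tends to zero by continuity of translation in $L^2$.

Next, $\xi_i-\eta_i=e_i-\alpha_i-(\bar c_i-c_s)$ is a martingale difference with $L^2$ norm $O(h^H)$. Hence
$$\sqrt n\,\mathcal O_n=\sum_i z_i+o_P(1),\qquad z_i=n^{-1/2}D_i[\eta_i].$$

We apply Jacod's stable limit theorem [12, Theorem 2.2.15]. Write $E_i=E[\,\cdot\mid\mathcal F_{(i-1)/n}]$. For martingale differences $z_i$, that theorem gives the claimed limit if, in probability and for each $t$,
$$\sum_{i\le nt}E_iz_i^2\to\int_0^t\upsilon(c_u)\,du,\qquad \sum_iE_iz_i^4\to0,\qquad \sum_{i\le nt}E_i[z_i\Delta_iN]\to0 .$$
Here $N$ ranges over the components of $W$ and the bounded martingales orthogonal to $W$.

We have $E_iz_i^2=\upsilon(c_s)/n$, and $\upsilon$ is Lipschitz on $K$. So the first condition follows from (R). The second sum is $O(1/n)$. In the third, every summand vanishes. For components of $W$ this follows by parity. For orthogonal $N$ it follows because $z_i$ is a stochastic integral with respect to $W$.

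Finally, the variance estimator is consistent because $\upsilon$ is Lipschitz and $\|\hat c_s-c_s\|_3\lesssim\delta\to0$. ∎

## 5. A volatility that is invisible on the grid

In this section the grid has spacing one. We work in $\mathbb R^2$, where half the squared norm of a standard Gaussian vector is exponential. This makes the construction explicit. All constants are absolute, apart from their dependence on $p$.

For $\zeta\in\mathbb C$ with $|\zeta|\le1/2$, put
$$\theta(\zeta)=\frac{\operatorname{Re}\zeta}{1+\operatorname{Im}\zeta}.$$
This function is Lipschitz and bounded by one.

**Lemma 6.** For $|\zeta|\le1/2$ and $0\le w\le1/2$ there is a smooth radial map $T=T_{\zeta,w}:\mathbb R^2\to\mathbb R^2$ with the following properties. Its Jacobian is symmetric, and $T$ is the identity when $w=0$. If $G\sim N(0,I)$, then $T(G)$ has density
$$z\mapsto\frac{1+\operatorname{Im}\big(\zeta(1-\mathrm iw)e^{\mathrm iw|z|^2/2}\big)}{1+\operatorname{Im}\zeta} \tag{5}$$
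with respect to $N(0,I)$. Moreover,
$$|\nabla T(z)-I|\lesssim w,\qquad \big|\nabla T(z)-\big(1+\tfrac12w\theta(\zeta)\big)I\big|+|\nabla^2T(z)|\lesssim w^2(1+|z|)^3. \tag{6}$$

*Proof.* Let
$$\Psi(x)=\log\frac{1+\operatorname{Im}(\zeta e^{\mathrm ix})}{1+\operatorname{Im}\zeta}.$$
Then $\Psi(0)=0$, $\Psi'(0)=\theta(\zeta)$ and $|\Psi'|\le1$, and $\Psi''$, $\Psi'''$ are bounded. Let $\psi$ be the inverse of the increasing map $x\mapsto x-w\Psi(x)$. Define
$$q(y)=\frac{\psi(y)}y=\int_0^1\psi'(ty)\,dt,\qquad f=\sqrt q,\qquad T(z)=f(w|z|^2/2)\,z .$$

Let $w>0$. The variable $r=|G|^2/2$ is standard exponential, and $|T(G)|^2/2=\psi(wr)/w$. Hence, for $u\ge0$,
$$P\big(|T(G)|^2/2>u\big)=P\big(r>u-\Psi(wu)\big)=e^{-u}\,\frac{1+\operatorname{Im}(\zeta e^{\mathrm iwu})}{1+\operatorname{Im}\zeta}.$$
Differentiating and using rotational invariance gives (5).

Since $\psi'=1/(1-w\Psi'(\psi))$, we have $\psi'\in[2/3,2]$ and $|\psi'-1|+|\psi''|+|\psi'''|\lesssim w$. Also $yq'(y)=\psi'(y)-q(y)$. Consequently
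$$|f-1|+|f'|+|f''|+|yf'(y)|\lesssim w,\qquad f(0)=1+\tfrac12w\theta(\zeta)+O(w^2).$$
With $y=w|z|^2/2$ we have $\nabla T(z)=f(y)I+wf'(y)zz^\top$. This formula and its derivative give (6). ∎

For a square-integrable variable $F$, put $N_s(F)=\|F-E[F\mid\mathcal F_s]\|_2$. This seminorm is the $L^2$ distance from $F$ to the $\mathcal F_s$-measurable variables. Hence $N_s(\phi(F))\le\operatorname{Lip}(\phi)N_s(F)$ whenever $\phi$ is Lipschitz on a convex set containing the range of $F$.

**Proposition 7.** There is $\varepsilon_0>0$ with the following property. Let $k\ge3$ and $0<\varepsilon\sqrt k\le\varepsilon_0$. Let $(\mathcal F_t)$ be generated by a planar Brownian motion $W$ and an independent fair sign $U$, known at time $0$. There is a continuous adapted $2\times2$ matrix process $(\sigma_t)_{0\le t\le k}$ such that, with $c=\sigma\sigma^\top$:

**(a)** $\sigma_0=\sigma_k=I$ and $|\sigma_t-I|\lesssim\varepsilon$.

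**(b)** The vectors $Z_j=\int_{j-1}^j\sigma\,dW$, $1\le j\le k$, are independent and exactly $N(0,I)$.

**(c)** $\|\sigma_t-\sigma_s\|_p\lesssim\varepsilon\sqrt{(t-s)/k}$ for all $s<t$ and $p\ge2$.

**(d)** $N_s(c_t)\lesssim\varepsilon^2\sqrt{t-s}$ for all $s<t$.

**(e)** There is a scalar process $\nu$ with $|\nu_t|\le\varepsilon$ such that
$$\|c_t-(1+\nu_t)I\|_2\lesssim\frac{\varepsilon}{\sqrt k},\qquad \frac1k\int_0^kE\nu_t^2\,dt\gtrsim\varepsilon^2 .$$

*Proof.* **Construction.** Put
$$w_j=\frac\varepsilon k\min(j-1,k-j),\qquad \chi(v)=(1-v)(1-3v).$$
On $[0,1]$ we have $\chi(0)=1$, $\chi(1)=0$, $\int_0^1\chi=0$ and $|1-\chi(v)|\le4v$.

Start from $\zeta_0=U/4$ and $x_1=I$. Suppose the $\mathcal F_{j-1}$-measurable variables $\zeta_{j-1}$ and $x_j$ have been defined. Let $T_j=T_{\zeta_{j-1},w_j}$. By symmetry, the Gaussian average of $\nabla T_j$ equals $y_jI$ for a scalar $y_j$. Define
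$$m_j(v)=\chi(v)\,x_j^2+(1-\chi(v))\,y_j^2I,\qquad G_j=\frac1{y_j}\int_0^1m_j(v)^{1/2}\,dW_{j-1+v},$$
$$Z_j=T_j(G_j),\qquad x_{j+1}=\nabla T_j(G_j),\qquad \zeta_j=\zeta_{j-1}(1-\mathrm iw_j)e^{\mathrm iw_j|Z_j|^2/2}.$$

These definitions make sense when $\varepsilon_0$ is small. Indeed, $|\zeta_j|\le\frac14e^{k\varepsilon^2/2}\le\frac12$. By (6), the symmetric matrices $x_j$, $y_jI$ and $m_j(v)$ are within $O(\varepsilon)$ of $I$.

Since $\int_0^1m_j=y_j^2I$, the vector $G_j$ is $N(0,I)$ and independent of $\mathcal F_{j-1}$. For $t=j-1+v$ with $0\le v\le 1$, set
$$\beta_j(v)=E[\nabla T_j(G_j)\mid\mathcal F_t],\qquad \sigma_t=y_j^{-1}\beta_j(v)\,m_j(v)^{1/2}. \tag{7}$$
The map $T_j$ is odd, so $E[Z_j\mid\mathcal F_{j-1}]=0$. The Clark–Ocone formula, applied conditionally on $\mathcal F_{j-1}$, gives $Z_j=\int_{j-1}^j\sigma\,dW$.

**Proof of (a).** We have $\beta_j(0)=y_jI$ and $\beta_j(1)=x_{j+1}$. So on the $j$th cell, $\sigma$ starts at $x_j$ and ends at $x_{j+1}$. It is therefore continuous across grid points, which is the purpose of the factor $m_j$. Since $w_k=0$, we have $x_{k+1}=I$. The uniform bound follows from (6).

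**Proof of (b).** By (5), the density of $Z_j$ given $\mathcal F_{j-1}$, relative to $N(0,I)$, is
$$\frac{1+\operatorname{Im}\zeta_j}{1+\operatorname{Im}\zeta_{j-1}} .$$
The product telescopes, and $\operatorname{Im}\zeta_0=0$. Given $U$, the vector $(Z_1,\dots,Z_k)$ thus has density
$$1+\frac U4\operatorname{Im}\prod_{j=1}^k(1-\mathrm iw_j)e^{\mathrm iw_j|z_j|^2/2}$$
relative to the standard Gaussian law. Its average over $U=\pm1$ is one.

**Basic estimates.** The sequence $U\zeta_j$ is a function of $Z_1,\dots,Z_j$ alone. By (b) it is a martingale in their natural filtration, because $Ee^{\mathrm iwr}=(1-\mathrm iw)^{-1}$ for a standard exponential $r$. Its increments are bounded by $\varepsilon(1+|Z_j|^2)$. BDG gives
$$\|\zeta_j-\zeta_l\|_p\lesssim\varepsilon\sqrt{|j-l|}. \tag{8}$$
Put $\mu_j=\frac12w_j\theta(\zeta_{j-1})$. Using $\varepsilon^2\le\varepsilon/\sqrt k$,
$$\|\mu_j-\mu_l\|_p\lesssim\varepsilon\frac{|j-l|}k+\varepsilon^2\sqrt{|j-l|}\lesssim\varepsilon\sqrt{\frac{|j-l|}k}. \tag{9}$$
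By (6), and by the Clark–Ocone formula for $\nabla T_j(G_j)$ together with BDG,
$$\|\beta_j(v)-(1+\mu_j)I\|_p\lesssim\varepsilon^2,\qquad \|\beta_j(v)-\beta_j(v')\|_p\lesssim\varepsilon^2|v-v'|^{1/2}. \tag{10}$$

**Proof of (c).** For $j\ge2$, (9) and (10) give
$$\|x_j-y_jI\|_p=\|\beta_{j-1}(1)-\beta_j(0)\|_p\lesssim\varepsilon/\sqrt k .$$
For $j=1$ the left side is zero. Hence $\|m_j(v)-m_j(v')\|_p\lesssim|v-v'|\,\varepsilon/\sqrt k$. Together with (7) and (10), this proves (c) within one cell. By continuity, (c) holds whenever $t-s\le1$.

Comparing $\sigma_t$ with $\sigma_j=\beta_j(1)$ now gives
$$\|\sigma_t-(1+\mu_j)I\|_p\lesssim\varepsilon/\sqrt k\qquad(j-1\le t\le j). \tag{11}$$
For $t-s>1$, (c) follows from (9) and (11).

**Proof of (d).** It suffices to bound $N_s(\sigma_t)$. Let $t=j-1+v$. If $s\ge j-1$, then $y_j$ and $m_j$ are $\mathcal F_s$-measurable, and the claim follows from (10).

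Now let $s<j-1$, so that $v\le\min(1,t-s)$. By (10), $\|\sigma_t-m_j(v)^{1/2}\|_2\lesssim\varepsilon^2\sqrt v$. Since $|1-\chi(v)|\le4v$,
$$N_s(\sigma_t)\lesssim\varepsilon^2\sqrt v+N_s(x_j)+v\,N_s(y_j). \tag{12}$$
For $l\le j$, compare $\zeta_{l-1}$ with the $\mathcal F_s$-measurable variable $\zeta_{(l-1)\wedge\lfloor s\rfloor}$. By (8) and (10), for every $v'$,
$$N_s(\beta_l(v'))\lesssim\varepsilon^2+\varepsilon N_s(\zeta_{l-1})\lesssim\varepsilon^2\sqrt{1+t-s}.$$
This bounds the last term of (12) by a constant times $\varepsilon^2\sqrt{t-s}$. It gives the same bound for $N_s(x_j)$ when $t-s\ge1$.

If $t-s<1$, then $s$ lies in cell $j-1$. The second estimate in (10), applied to $x_j=\beta_{j-1}(1)$, gives $N_s(x_j)\lesssim\varepsilon^2\sqrt{j-1-s}$. This proves (d).

**Proof of (e).** Take $\nu_t=2\mu_j$ on cell $j$. The approximation follows from (11). Since $\theta(\zeta_0)=U/4$, (8) gives
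$$\|\theta(\zeta_{j-1})\|_2\ge\tfrac14-C\varepsilon\sqrt k\ge\tfrac18$$
when $\varepsilon_0$ is small. Finally, $k^{-1}\sum_jw_j^2\gtrsim\varepsilon^2$. ∎

**The case $k=1$.** Here we use the deterministic block $\sigma_t=(1+\varepsilon\sin2\pi t)^{1/2}I$. It satisfies (a)–(e), with no approximation error in (e). This is an aliasing argument of the kind familiar from fixed-design regression.

## 6. The lower bounds

Suppose first that $\kappa\ge1/2$. Choose an interior point $c^\circ$ of $K$ with $Dg(c^\circ)\ne0$. Compare the constant covariances $c^\circ$ and $c^\circ+n^{-1/2}Dg(c^\circ)$. The Kullback–Leibler divergence between the two samples is bounded, and the values of $V$ differ by order $n^{-1/2}$. Le Cam's two-point lemma gives the lower bound in Theorem 1.

For the rest of this section assume $\kappa<1/2$. Then $H<1/2$ and $n^{-\rho}=h_*^{2H}$.

**Step 1: scaling.** Let
$$k=\lceil nh_*\rceil,\qquad h=k/n,\qquad \varepsilon=\gamma h^H,$$
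where $\gamma>0$ is a small constant. If $\kappa=2H$, then $k=1$. Otherwise $k\to\infty$. By (1),
$$\varepsilon\sqrt k\lesssim\gamma h^{\kappa-H}\le\gamma,\qquad \varepsilon^2\sqrt k\lesssim\gamma^2h^\kappa .$$
So Section 5 applies for large $n$. By Brownian scaling, we may place its block on any grid interval of length $h$. For $s<t$ in this interval, (c) and (d) become
$$\|\sigma_t-\sigma_s\|_p\lesssim\varepsilon\Big(\frac{t-s}h\Big)^{1/2}\le\gamma(t-s)^H,\qquad
N_s(c_t)\lesssim\varepsilon^2\sqrt k\Big(\frac{t-s}h\Big)^{1/2}\lesssim\gamma^2(t-s)^\kappa . \tag{13}$$

**Step 2: concatenation.** Place countably many such blocks, possibly built for different $n$, on intervals with disjoint interiors. Give them independent $\mathcal F_0$-measurable signs, and set $\sigma=I$ elsewhere.

The final bounds in (13) then hold for all $s<t$. To see this, suppose $s$ and $t$ are not in a common block. For the first bound, compare each of $\sigma_s$ and $\sigma_t$ with the value $I$ at a block endpoint in $[s,t]$. For the second, suppose $t$ lies in a block starting at $t'\ge s$. Then $E[c_t\mid\mathcal F_{t'}]$ is $\mathcal F_0$-measurable, so $N_s(c_t)=N_{t'}(c_t)$.

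The bounds also survive if blocks are replaced by $\sigma=I$ according to independent $\mathcal F_0$-measurable coins.

**Step 3: embedding in dimension $d$.** Since $g$ is not affine, $Q=D^2g(c^\circ)\ne0$ at some interior point $c^\circ$ of $K$. Matrices $uu^\top$ span the symmetric matrices, so $Q[uu^\top,vv^\top]\ne0$ for some $u,v$. Hence $Q[\Sigma,\Sigma]\ne0$ for one of
$$\Sigma=uu^\top,\qquad \Sigma=vv^\top,\qquad \Sigma=uu^\top+vv^\top .$$
Replacing $g$ by $-g$ if necessary, assume $Q[\Sigma,\Sigma]>0$. Rescale $\Sigma$ so that $c^\circ-\Sigma$ is positive definite, and write $\Sigma=\Lambda\Lambda^\top$ with $\Lambda\in\mathbb R^{d\times2}$.

With $\sigma,c$ the planar processes above and $W'$ an independent Brownian motion, put
$$X_t=\Lambda\int_0^t\sigma\,dW+(c^\circ-\Sigma)^{1/2}W'_t .$$
Its spot covariance is $c^X_t=c^\circ+\Lambda(c_t-I)\Lambda^\top$. For small $\gamma$, (a) and (13) show that $X\in\mathcal P$, with $\Phi=0$ and $A_{s,t}=E[c^X_t\mid\mathcal F_s]$.

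**Step 4: separation.** Let $J$ be a fixed interval with endpoints on the grid. Fill it with $\lfloor|J|/h\rfloor$ consecutive blocks built for $n$. By (b), the sampled increments of $X$ in $J$ are i.i.d. $N(0,c^\circ/n)$. This is exactly their law when $\sigma\equiv I$.

Put $\Delta_J=\int_J\{g(c_t^X)-g(c^\circ)\}\,dt$. By Taylor's theorem and (a),
$$g(c_t^X)-g(c^\circ)=Dg(c^\circ)[\Lambda(c_t-I)\Lambda^\top]+\tfrac12\nu_t^2\,Q[\Sigma,\Sigma]+O\big(\varepsilon|c_t-(1+\nu_t)I|+\varepsilon^3\big).$$
By (b) and the Itô isometry, the integral of $c_t-I$ over each block has mean zero. By (e), the remainder has mean $o(\varepsilon^2)$, and so $E\Delta_J\gtrsim|J|\varepsilon^2$ for large $n$.

The blocks are independent and each contributes $O(h\varepsilon)$. Thus $\operatorname{Var}\Delta_J\lesssim h\varepsilon^2$. This is $o(\varepsilon^4)$ because $H<1/2$. By Chebyshev's inequality, there is $\lambda>0$, independent of $J$, such that
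$$P\big(\Delta_J\ge2\lambda|J|\,n^{-\rho}\big)\to1. \tag{14}$$

*Proof of the lower bound in Theorem 1.* Take $J=[0,1]$ and $r=\lambda n^{-\rho}$. Let $P_0$ be the model with $\sigma\equiv I$ and $P_1$ the model with blocks. For any estimator, $\tilde V_n-g(c^\circ)$ has the same law under both. Hence
$$\begin{aligned}
&P_0(|\tilde V_n-V|\ge r)+P_1(|\tilde V_n-V|\ge r)\\
&\qquad\ge P_0\big(\tilde V_n-g(c^\circ)\ge r\big)+P_1\big(\tilde V_n-g(c^\circ)<r\big)-P_1(\Delta_J<2r)=1-o(1).
\end{aligned}\tag{15}$$
The maximal risk is therefore at least $(\frac12-o(1))\,r$. ∎

*Proof of Theorem 2.* Let $J_m=[2^{-m},2^{1-m}]$ for $m\ge1$. Choose increasing multiples $n_m$ of $2^m$, so large that
$$r_m:=\lambda2^{-m}n_m^{-\rho}\ge m\,a_{n_m}$$
and that the probability in (14), for $J_m$ and $n_m$, is at least $1-1/m$.

Let $\omega_m\in\{0,1\}$ be independent fair coins, known at time $0$. On $J_m$, use the blocks built for $n_m$ if $\omega_m=1$, and use $\sigma=I$ otherwise. By Steps 2 and 3, this defines one martingale in $\mathcal P$.

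Write $V=V_m+\omega_m\Delta_{J_m}$, where
$$V_m=|J_m|\,g(c^\circ)+\int_{[0,1]\setminus J_m}g(c_t^X)\,dt .$$
The constructions on different intervals are independent. By Step 4, the joint law of $V_m$ and the sample at frequency $n_m$ does not depend on $\omega_m$. So $\tilde V_{n_m}-V_m$ has the same law given $\omega_m=0$ as given $\omega_m=1$. The argument of (15) yields
$$P\big(|\tilde V_{n_m}-V|\ge m\,a_{n_m}\big)\ge\tfrac12(1-1/m).\qquad∎$$

## 7. Volterra models and price jumps

**Proposition 8.** Let $\sigma_t=f(v_t)$, where $f$ is $C^2$ with bounded first and second derivatives and $ff^\top\in K$. Suppose $b$ is bounded and
$$v_t=v_t^0+\int_0^t(t-u)^{H-1/2}\,(a_u\,du+\vartheta_u\,dW_u).$$
Assume that:

- the path $v^0$ is $\mathcal F_0$-measurable, and $\|v^0_t-v^0_s\|_3\le C|t-s|^H$;
- $a$ and $\vartheta$ are progressively measurable and bounded in $L^3$;
- $\|\vartheta_t-\vartheta_s\|_2\le C|t-s|^{H'}$ for some $H'\in[0,H]$.

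Then $X\in\mathcal P(H,H+H',L)$ for some $L$.

*Proof.* By scaling,
$$\int_0^t\big\{(t-u)^{H-1/2}-(s-u)^{H-1/2}1_{u<s}\big\}^2du=O\big((t-s)^{2H}\big).$$
The BDG, Minkowski and Cauchy–Schwarz inequalities give $\|v_t-v_s\|_3=O((t-s)^H)$. This proves (R).

The increment $v_t-v_s$ is the sum of an $\mathcal F_s$-measurable variable, the integral $\int_s^t(t-u)^{H-1/2}\vartheta_s\,dW_u$, and the remainder
$$\int_s^t(t-u)^{H-1/2}\big(a_u\,du+(\vartheta_u-\vartheta_s)\,dW_u\big).$$
The remainder has $L^2$ norm $O((t-s)^{H+H'})$. Linearizing $ff^\top$ at $v_s$ adds an error with $L^{3/2}$ norm $O(\|v_t-v_s\|_3^2)=O((t-s)^{2H})$. This proves (F). ∎

If $\vartheta$ is constant or a Lipschitz function of $v$, then $H'=H$. **Theorem 3 then applies for every $H>1/4$, with arbitrary leverage.**

The rough Bergomi model has $f=\exp$. Modifying $f$ outside compact intervals shows that Theorem 3 holds for it when $H>1/4$, in restriction to the event that $c$ stays in the interior of $K$.

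**Proposition 9.** Suppose we observe $X'=X+\mathcal J$, where $X\in\mathcal P$ and
$$\mathcal J_t=\int_0^t\!\!\int\varphi(s,z)\,\pi(ds,dz).$$
Here $\pi$ is an $(\mathcal F_t)$-Poisson measure with intensity $ds\,\Pi(dz)$, and $\varphi$ is predictable. Assume $|\varphi(s,z)|\le\bar\varphi(z)$, with $\int(\bar\varphi^{\,r}\wedge1)\,d\Pi\le L$ for some $r\in(0,1)$. Let $u=n^{-\varpi}$ with $1/(4-2r)<\varpi<1/2$, and replace $Y_i$ by
$$Y_i'=n\,\Delta_iX'\,\Delta_iX'^\top\,1_{\{|\Delta_iX'|\le u\}} .$$
Then Theorems 1 and 3 remain valid.

*Proof.* Constants may now depend on $r$ and $\varpi$. On $\{|\Delta_iX|\le u/2\}$ we have
$$|Y_i'-Y_i|\lesssim nu\,(|\Delta_i\mathcal J|\wedge u),$$
as one sees by treating $|\Delta_i\mathcal J|\le u/2$ and $|\Delta_i\mathcal J|>u/2$ separately. Moreover,
$$E_i\big[|\Delta_i\mathcal J|\wedge u\big]\le n^{-1}\int(\bar\varphi\wedge u)\,d\Pi\le Ln^{-1}u^{1-r}.$$
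On $\{|\Delta_iX|>u/2\}$ we have $|Y_i'-Y_i|\le5|Y_i|$. By Markov's inequality, this event contributes less than any power of $n^{-1}$. Thus $E_i|Y_i'-Y_i|\lesssim u^{2-r}$.

Keep the pilot in (2) fixed and replace the $Y_i'$ in the block by the $Y_i$. Each product involves distinct indices, so successive conditioning bounds the $L^1$ change by $O(u^{2-r})$.

Next, (2) is Lipschitz in $\hat c_s\in K$, and its Lipschitz constant has bounded expectation given $\mathcal F_s$. The two pilots differ by $O(u^{2-r})$ in $L^1$. So the estimator differs from $\hat V_n$ by $O(u^{2-r})=o(n^{-1/2})$ in $L^1$. The lower bound persists because $\mathcal J=0$ is allowed. ∎

**Scope.** The results assume regular sampling without microstructure noise. At $\kappa=1/2$ we obtain the exact rate but no limit law. The lower bounds concern the nonparametric classes $\mathcal P$, and they do not exclude faster rates within a particular parametric rough volatility model.
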